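\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ereg}{\varepsilon_{\mathrm{reg}}}

\title{How Much Can Regular Resolution Save over Exhaustive Search?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every unsatisfiable $k$-CNF formula on $n$ variables has a regular resolution
refutation of size $2^{(1-\Omega(1/k))n}$. Beck and Impagliazzo showed that the
worst-case savings in the exponent tend to zero as $k$ grows, and Bonacina and
Talebanfard bounded them by $\tilde O(k^{-1/4})$. We close this gap. There are
unsatisfiable $k$-CNF formulas all of whose regular refutations have size
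$2^{(1-O(1/k))n}$, so the savings are $\Theta(1/k)$. In other words, the Super
Strong Exponential Time Hypothesis holds for regular resolution.

Second, we allow every variable to be resolved many times. Lower bounds of the
form $2^{(1-\varepsilon)n}$ were known for refutations of depth $n$. We prove
them for every linear depth: there are $k$-CNF formulas whose refutations of
depth $\gamma kn$ have size $2^{(1-O(\sqrt{\gamma\log(2/\gamma)}))n}$, for all
$1/k\le\gamma\le1$. The same formulas require width $(1-O(\log k/k))n$ in
unrestricted resolution.

Both results are unconditional. Their proofs use a device resembling the random universal padding that
Lagerkvist and Wahlstr\"om used for lower bounds on SAT problems with a partial
polymorphism.
\end{abstract}

\section{Introduction}\label{sec:intro}

When a DPLL procedure, the Davis--Putnam procedure or a clause-learning solver
reports that a formula is unsatisfiable, its run can be read as a resolution
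refutation. Lower bounds for resolution therefore apply to these algorithms
whatever heuristics they use. Bounds of the form $2^{\Omega(n)}$ are classical.
But how close to the trivial bound $2^n$ can the size of a refutation be forced?

To make the question precise, recall that a refutation is \emph{regular} if no
variable is resolved twice on one path. The runs of DPLL and of the
Davis--Putnam procedure are of this kind. Let $S(k,n)$ be the largest value, over
unsatisfiable $k$-CNF formulas on at most $n$ variables, of the size of a
smallest regular refutation. The \emph{savings} of regular resolution are
\[
  \ereg(k)=\liminf_{n\to\infty}\Bigl(1-\frac{\log S(k,n)}{n}\Bigr).
\]
The Strong Exponential Time Hypothesis (SETH), restricted to regular resolution,
says that $\ereg(k)\to0$. The \emph{Super Strong} hypothesis (see~\cite{Vyas})
says that $\ereg(k)=O(1/k)$. The first statement was proved by Beck and
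Impagliazzo~\cite{BI}. Towards the second, the best published bounds that we know
of are those of Bonacina and Talebanfard~\cite{BT16,BT17},
\[
  \Omega(1/k)\le\ereg(k)\le\tilde O(k^{-1/4}).
\]
Recent preprints claim to refute even the Exponential Time Hypothesis for general
algorithms (see the account in~\cite{Gaspers}). The question for resolution is
unaffected by these claims, and we use no hypothesis.

This paper makes two contributions. We determine $\ereg(k)$ up to a constant
factor, and we extend lower bounds of SETH strength from refutations of depth $n$
to refutations of any linear depth.

\subsection{Padding as a source of lower bounds}\label{sec:idea}

Our method resembles a construction of Lagerkvist and Wahlstr\"om~\cite{LW},
made for a different purpose. They reduce CNF-SAT to SAT problems whose
constraints are closed under a partial operation. To this end they append random
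parity checks to the variables. A union bound over all possible applications of
the operation shows that this pad leaves only trivial applications. The pad is
\emph{universal}: one choice serves all constraints, so it is paid for once, and
the loss in the exponent is its length. For operations on level $k$ of their
hierarchy the loss is $O(\log k/k)$.

Our argument has a similar shape, with the query strategies of a refutation in place of
the applications of an operation. The variables are split into blocks of size
$\Theta(k)$. Each block is padded with a random function of its variables, and
all constraints are stated in terms of the pads. A union bound shows that no
order of queries is likely to reveal a pad before nearly the whole block has been
read. Again the loss is the length of the pads. Pads of $\Theta(\log k)$ bits
would reproduce the rate $\log k/k$. To reach $1/k$ we use pads of
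\emph{variable} length and show that their average length can be kept constant.

Another of our devices loosely resembles the \emph{argument padding} of~\cite{LW}. There, an
operation receives extra arguments that never affect its value but limit where it
can be applied. Here, a clause receives extra variables that do not affect the
meaning of the formula but limit where a regular refutation can use it.

\subsection{Our results and structure of the paper}

\paragraph{The savings of regular resolution.}
The main result, Theorem~\ref{thm:regular}, gives $k$-CNF formulas that need
regular refutations of size $2^{(1-C/k)n}$, for an absolute constant $C$. Hence
$\ereg(k)=\Theta(1/k)$.

\paragraph{Beyond regularity.}
Theorem~\ref{thm:depth} gives a second family of $k$-CNF formulas with the
following properties.
\begin{itemize}
\item For $1/k\le\gamma\le1$, refutations of depth at most $\gamma kn$ save
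  $O(\sqrt{\gamma\log(2/\gamma)})$. Thus SETH holds for resolution of depth $Dn$
  whenever $D=o(k)$. This includes refutations that resolve each variable at most
  $D$ times on each path.
\item Refutations of depth at most $n$ save $O(\log^2k/k)$.
\item Every refutation, of any depth, has width $(1-O(\log k/k))n$. The earlier
  bound was $(1-\tilde O(k^{-1/3}))n$~\cite{BT16}.
\end{itemize}
Section~\ref{sec:structure} develops the combinatorics.
Section~\ref{sec:upper} recalls the upper bound, and Section~\ref{sec:lower}
constructs the pads and proves the lower bounds.

\subsection{Technical notes and proof methods}

Each of $N$ blocks is a pigeon, and its pad names one of $N-1$ holes. Every pigeon
has its own ordering of the holes, and early holes get short names. While $d$
variables of a block are unread, the pigeon can typically still be sent to any of
its first $2^{\Omega(d)}$ holes. Reading variables thus shrinks a list of
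available holes.

An adversary walks through the refutation and answers queries by tossing coins. It
ensures that for most pigeons $p$, all pigeons other than $p$ can be placed in
distinct holes. If shrinking a list would destroy this property, it fixes the
rest of the block instead, at the price of $d$ coins. The main combinatorial step,
Lemma~\ref{lem:few}, shows that this happens to only $2^{-\Omega(d)}N$ blocks for
each $d$. In total $O(N)=O(n/k)$ coins are lost.

A regular refutation could still be small if it forgot the outcomes of the coins.
To prevent this we run two copies of the pigeonhole principle. A clause forbids a
collision in hole $h$ of the first copy together with one in hole $h'$ of the
second, and it also mentions every variable of block $h+h' \bmod N$. More than
half of the holes stay possible in each copy. Hence any block may yet be needed,
and nothing can be forgotten.

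For linear depth the adversary starts from an arbitrary assignment and changes it
as seldom as it can. It fixes a pad when its block has $t$ free variables, and
releases it only when the block has more than $2t$. Every change then costs the
refutation $t$ steps. So every assignment is close to one that falsifies a very
wide clause, and there must be many such clauses.

\subsection{Related work}

Pudl\'ak and Impagliazzo~\cite{PI} proved the first bounds $2^{(1-\varepsilon)n}$,
for tree-like resolution, and our coin-tossing adversary is a version of their
Delayer. Bonacina and Talebanfard~\cite{BT17} extended the result of~\cite{BI} to
refutations in which a small fraction of the variables may be resolved repeatedly
on each path. That restriction is of a different kind from a bound on depth.
Efremenko and Itsykson~\cite{EI} proved bounds $2^{(1-\varepsilon)n}$ for depth
$n$, even in resolution over parities, which we do not treat. Larger depth is
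handled in~\cite{IPS}, with bounds that are not of SETH strength. For the PPSZ
algorithm with small resolution width, savings $O(1/k)$ were proved by Scheder and
Talebanfard~\cite{ST}.

Several of our ingredients have precedents. Composing a hard formula with a
function of each block is the method of~\cite{BI,BT17}, and~\cite{EI} uses random
functions for this purpose. Pigeonhole formulas on expanders come from Ben-Sasson
and Wigderson~\cite{BW}. Alekhnovich, Johannsen, Pitassi and Urquhart~\cite{AJPU}
added irrelevant literals to clauses in order to obstruct regular refutations.
Lemma~\ref{lem:good} is the extendability argument of Feldman, Friedman and
Pippenger~\cite{FFP} and Haxell~\cite{Haxell}, and we use it as a strategy in the
sense of Atserias and Dalmau~\cite{AD}.

\subsection{Concluding remarks and open questions}

We do not prove SETH for unrestricted resolution. There the best lower bound that
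we know of remains $(3/2)^{(1-\varepsilon)n}$~\cite{BI}. Our results show that a
proof of a general upper bound $(2-\delta)^n$ would have to construct refutations
of depth $\Omega_\delta(kn)$.

\section{Preliminaries}

Logarithms are to base $2$. We write $\N=\{1,2,\dots\}$ and $[m]=\{1,\dots,m\}$.
A $k$-CNF formula has at most $k$ literals in each clause.

\subsection{Resolution}

The resolution rule derives $C\lor C'$ from the premises $C\lor v$ and
$C'\lor\neg v$. The variable $v$ is the \emph{pivot}. A \emph{refutation} of $F$
is a derivation of the empty clause from the clauses of $F$, which we call
\emph{axioms}. We view it as an acyclic graph in which each derived clause points
to its premises. Its \emph{size} is its number of clauses, its \emph{width} is the
largest number of variables in a clause, and its \emph{depth} is the length of a
longest path. It is \emph{regular} if the pivots along every path are distinct.

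If an assignment falsifies a derived clause and gives a value to the pivot, then
it falsifies one of the premises. That premise contains no new variable other than
the pivot. We use this to walk from the empty clause towards the axioms, and we
say that each step \emph{queries} its pivot.

\subsection{Blocks and decision trees}

Our formulas have $n=\ell N$ variables, split into $N$ \emph{blocks} of $\ell$
variables. Throughout, $\ell$ exceeds a suitable absolute constant and
$N\ge2^\ell$. A \emph{subcube} of $\bits^\ell$ of \emph{dimension} $d$ is obtained
by fixing $\ell-d$ coordinates. A \emph{$d$-tree} is a decision tree on
$\bits^\ell$ that queries exactly $\ell-d$ distinct coordinates on every branch.
Its leaves partition $\bits^\ell$ into $2^{\ell-d}$ subcubes of dimension $d$.

\subsection{List systems}

The blocks are indexed by the set of \emph{pigeons} $P=\{0,\dots,N-1\}$. The set
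of \emph{holes} is $H=\{1,\dots,N-1\}$. For $s\in[\ell]$ we put
$\varphi_s=N/2^s$, so that $\varphi_s\ge1$.

\begin{definition}
A \emph{list system} $A$ gives each pigeon $i$ a non-empty list $A_i\subseteq H$.
A \emph{matching} of $X\subseteq P$ is an injective map $\mu\colon X\to H$ with
$\mu(i)\in A_i$ for all $i\in X$. A pigeon $p$ is \emph{spare} if
$P\setminus\{p\}$ has a matching, and $R(A)$ is the set of spare pigeons. We call
$A$ \emph{$s$-safe} if $|P\setminus R(A)|<\varphi_s$.
\end{definition}

An $s$-safe system is $s'$-safe for every $s'\le s$. We write
$A(X)=\bigcup_{i\in X}A_i$, and $A[i\gets B]$ for the system in which the list of
$i$ is replaced by $B$.

\section{Structure of List Systems under Restrictions}\label{sec:structure}

In this section we study how the set of spare pigeons changes when lists shrink.

\subsection{Nested expanding lists}

We first fix the order in which each pigeon names the holes.

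\begin{lemma}\label{lem:lists}
There are maps $e_i\colon\N\to H$, for $i\in P$, such that the lists
$L^s_i=\{e_i(a): a\le16^s\}$ have the following properties for all $s\in[\ell]$.
\begin{enumerate}
\item Every pigeon is spare in $L^s$.
\item If $X\subseteq P$ and $|X|\ge\varphi_s$, then
  $|H\setminus L^s(X)|<\varphi_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $e_i(1)$ and $e_i(2)$ so that they cover $\{i,i+1\}\cap H$. Then any $p$ is
spare, since each $i<p$ can take hole $i+1$ and each $i>p$ can take hole $i$.

Choose all other values independently and uniformly from $H$. Let $X\subseteq P$
and $Y\subseteq H$ both have at least $\varphi_s$ elements. Since
$16^s-2\ge8^s$, the probability that $L^s(X)$ avoids $Y$ is at most
$(1-2^{-s})^{8^s\varphi_s}\le\exp(-2^sN)$. The second property therefore fails
with probability at most $4^N\sum_{s\ge1}\exp(-2^sN)<1$.
\end{proof}

These maps are fixed for the rest of the paper.

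\subsection{Spare pigeons}

\begin{lemma}\label{lem:spare}
Let $A$ be a list system with $R=R(A)\ne\emptyset$.
\begin{enumerate}
\item $|A(R)|=|R|-1$.
\item For every $h\in A(R)$, all pigeons can be placed in holes from their lists
  so that $h$ is the only hole used more than once.
\item If at least $\varphi_s$ pigeons $j\in R$ have $A_j\supseteq L^s_j$, then
  $A$ is $s$-safe.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{1.} Let $p\in R$ and let $\mu$ be a matching of $P\setminus\{p\}$. It uses
every hole. Draw an arc $i\to j$ when $\mu(j)\in A_i$. If there is a path from $p$
to $q$, then moving each pigeon on it to the hole of its successor shows that $q$
is spare. Conversely, let $\mu'$ be a matching of $P\setminus\{q\}$ with $q\ne p$.
In the symmetric difference of $\mu$ and $\mu'$, the pigeons $p$ and $q$ have
degree one and all other vertices have degree zero or two. The alternating path
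between them gives a path from $p$ to $q$. Thus $R$ is the set of pigeons
reachable from $p$, and so $A(R)=\mu(R\setminus\{p\})$.

\emph{2.} Take $p\in R$ with $h\in A_p$. Match the other pigeons and put $p$ in
$h$.

\emph{3.} By the first item and Lemma~\ref{lem:lists},
$|R|-1=|A(R)|>N-1-\varphi_s$.
\end{proof}

As long as many pigeons have long lists, we can fix the hole of any one pigeon and
stay safe.

\begin{lemma}\label{lem:close}
Let $A$ be $s$-safe and let $i\in P$. Assume that at least $3\varphi_s$ pigeons
$j\ne i$ have $A_j\supseteq L^s_j$. Then $A[i\gets\{h\}]$ is $s$-safe for some
$h\in A_i$.
\end{lemma}
\begin{proof}
Let $U$ be the set of these pigeons $j$. For non-empty $B\subseteq A_i$ put
$r(B)=|R(A[i\gets B])\cap U|$. A matching uses at most one hole for $i$, so
$r(B\cup B')\le r(B)+r(B')$.

If $r(B)\ge\varphi_s$, then $A[i\gets B]$ is $s$-safe by Lemma~\ref{lem:spare},
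and hence $r(B)>|U|-\varphi_s\ge2\varphi_s$. So every value of $r$ is either below
$\varphi_s$ or above $2\varphi_s$. As $A$ is $s$-safe, $r(A_i)>2\varphi_s$. Let
$B$ be minimal with $r(B)>2\varphi_s$. If $|B|>1$, then $B$ is the union of two
smaller sets, each of value below $\varphi_s$, which is impossible. Hence
$B=\{h\}$ is as required.
\end{proof}

The hole provided by this lemma may have a long name. The next lemma shows that
long names are seldom of any advantage, in whatever order the lists shrink.

\begin{lemma}\label{lem:few}
Consider a finite sequence of list systems in which lists only shrink, and whose
last member has a spare pigeon. Let $s\in[\ell]$ and $X\subseteq P$. Assume that
each $i\in X$ has its own step, from a system $A$ to $A[i\gets\{h_i\}]$, at which
\[
  A_i\supseteq L^s_i
  \qquad\text{and}\qquad
  R(A[i\gets\{h_i\}])\not\subseteq R(A[i\gets L^s_i]).
\]
Then $|X|\le7\varphi_s$.
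\end{lemma}
\begin{proof}
Let $\mu$ be a matching of $P\setminus\{p\}$ in the last system. It is a matching
in all earlier systems as well, and $\mu(i)=h_i$ for $i\in X\setminus\{p\}$. Form
a digraph on $X\setminus\{p\}$ with an arc $i\to j$ whenever $i\ne j$ and
$\mu(j)\in L^s_i$.

We claim that every non-empty $X'\subseteq X\setminus\{p\}$ has a vertex $i$ that
lies on no cycle within $X'$ once at most one other vertex is deleted. Let $i$ be
the member of $X'$ whose step comes first, and let $A$ be the system before that
step. Then $A_j\supseteq L^s_j$ for all $j\in X'$. Choose $q$ spare in
$A[i\gets\{h_i\}]$ but not in $A[i\gets L^s_i]$. By Hall's theorem, some subset of
$P\setminus\{q\}$ has too few holes in $A[i\gets L^s_i]$. It has enough holes in
$A[i\gets\{h_i\}]$, so it is of the form $T\cup\{i\}$ with $i\notin T$. Putting
$K=A(T)\cup L^s_i$, we obtain
\[
  |K|\le|T|\qquad\text{and}\qquad|A(T)\cup\{h_i\}|\ge|T|+1.
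\]
In particular $\mu(i)=h_i\notin K$. The matching $\mu$ places at least $|T|-1$
pigeons of $T$ in $K$. So it places at most one pigeon from outside $T$ in $K$,
and that pigeon is not $i$. Delete it from $X'$ if it is there. Within what
remains, every arc that starts in $T\cup\{i\}$ ends at a pigeon placed in $K$,
hence in $T$. Since $i\notin T$, no cycle passes through $i$. This proves the
claim.

By induction, every $X'\subseteq X\setminus\{p\}$ has a subset of at least
$|X'|/2$ vertices that induces no cycle. Indeed, remove $i$ and the deleted
vertex, take such a subset of the rest, and add $i$ to it.

Let $Y$ be such a subset of $X\setminus\{p\}$, ordered so that all arcs go
forward, and let $m=\lfloor|Y|/2\rfloor$. The lists $L^s_j$ of the last $m$
members of $Y$ avoid the $m$ holes that $\mu$ gives to the first $m$ members. By
Lemma~\ref{lem:lists}, $m<\varphi_s$. Therefore
$|X|\le2|Y|+1<4\varphi_s+3\le7\varphi_s$.
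\end{proof}

\subsection{Matchings that can be undone}

Against refutations that are not regular, we must also be able to take pigeons out
of their holes.

\begin{lemma}\label{lem:good}
Let $s\in[\ell]$ and $a=\lceil\varphi_s\rceil$, with $3a<N$. There is a family of
matchings in $L^s$, called \emph{good}, with the following properties.
\begin{enumerate}
\item The empty matching is good, and so is every restriction of a good matching.
\item A good matching of fewer than $N-3a$ pigeons can be extended to any further
  pigeon so that it remains good.
\end{enumerate}
\end{lemma}
\begin{proof}
For a matching $\mu$ and $X\subseteq P$ put
\[
  f_\mu(X)=|L^s(X)\setminus\operatorname{im}\mu|
           -|X\setminus\operatorname{dom}\mu|.
\]
Call $\mu$ good if $f_\mu(X)\ge0$ whenever $|X|\le2a$. The empty matching is good
because every pigeon is spare in $L^s$. Removing a pigeon $i$ from $\mu$ leaves
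$f_\mu(X)$ unchanged if $i\in X$, and cannot decrease it otherwise.

Now let $\mu$ be good, with $|\mu|<N-3a$, and let
$i\notin\operatorname{dom}\mu$. Call $X$ \emph{tight} if $|X|\le2a$ and
$f_\mu(X)=0$. If $a\le|X|\le2a$, then $|L^s(X)|\ge N-a$ by Lemma~\ref{lem:lists},
so $f_\mu(X)\ge N-3a-|\mu|>0$. Tight sets thus have fewer than $a$ elements. As
$f_\mu$ is submodular, the union of two tight sets is tight.

Let $T$ be the union of all tight sets that avoid $i$. Since $f_\mu(T)=0$ and
$f_\mu(T\cup\{i\})\ge0$, there is a hole $h\in L^s_i$ outside
$L^s(T)\cup\operatorname{im}\mu$. Place $i$ in $h$. This changes $f_\mu(X)$ only
if $i\notin X$ and $h\in L^s(X)$, in which case it drops by one. No such $X$ is
tight, so the new matching is good.
\end{proof}

\paragraph{Section summary.}
While enough lists are long, any pigeon can be given a hole without losing safety.
At most $7N/2^s$ pigeons ever gain from a hole beyond their first $16^s$ choices.

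\section{Upper bounds for regular resolution}\label{sec:upper}

The matching upper bound is known~\cite{BT16,BT17}. We recall the short argument.

\begin{theorem}\label{thm:upper}
Every unsatisfiable $k$-CNF formula $F$ on $n$ variables has a regular refutation
of size at most $2^{n-\lfloor n/(28k)\rfloor+2}$.
\end{theorem}
\begin{proof}
We use the switching lemma in the following form~\cite{Beame}. Take a DNF with
terms of length at most $k$, and a uniformly random restriction that leaves
exactly $m\le n/7$ variables unset. Then the canonical decision tree of the
restricted DNF has height at least $j$ with probability at most $(7km/n)^j$.

Apply this to $\neg F$ with $m=\lfloor n/(28k)\rfloor$. The expected number of
leaves is at most $\sum_{j\ge0}2^j4^{-j}=2$. Since $\neg F$ is a tautology, every
leaf falsifies a clause of $F$. Fix a set of $m$ unset variables for which the
expectation is at most $2$. Query all other variables and then follow the
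canonical tree. This decision tree finds a falsified clause, has at most
$2^{n-m+1}$ leaves, and repeats no query. Resolving from the leaves upwards turns
it into a regular refutation with no more nodes.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first construct the pads, and then treat the two proof systems in turn.

\subsection{Padding functions}

For regular resolution, the pad of a block is a pair of positive integers. Small
pairs should remain available until the block has almost been read.

\begin{definition}
Let $g\colon\bits^\ell\to\N^2$. A subcube of dimension $d$ is \emph{complete} if
$g$ takes on it every value in $[16^s]^2$, where $s=\lfloor d/20\rfloor$.
\end{definition}

We do not ask that all subcubes be complete. It is enough that no order of queries
leads to many incomplete ones.

\begin{lemma}\label{lem:pad}
There is an absolute constant $d_0\ge40$ with the following property. For every
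$\ell\ge d_0$ there is a function $g\colon\bits^\ell\to\N^2$ such that, for
$d_0\le d\le\ell$, at most a fraction $d^{-3}$ of the leaves of any $d$-tree are
incomplete. In particular, $\bits^\ell$ is complete.
\end{lemma}
\begin{proof}
Choose the values of $g$ independently, taking $(a,b)$ with probability
$1/(a(a+1)b(b+1))$. Each value in $[16^s]^2$ has probability at least
$2^{-16s-2}$. A given subcube of dimension $d$ is therefore incomplete with
probability at most
\[
  256^s\exp(-2^{d-16s-2})\le\beta_d:=2^d\exp(-2^{d/5-2}).
\]
Fix $d_0\ge40$ so that $2(d+2)\beta_d^{1/d^3}\le2^{-d}$ for all $d\ge d_0$.

A $d$-tree has $m=2^{\ell-d}$ leaves. For $1\le j\le\ell-d$ it has $m/2^j$ nodes
with $d+j$ unread coordinates. By the weighted inequality of arithmetic and
geometric means, the number of $d$-trees is at most
\[
  \prod_{j\ge1}(d+j)^{m/2^j}
  \le\Bigl(\sum_{j\ge1}\frac{d+j}{2^j}\Bigr)^m=(d+2)^m.
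\]
The leaves of one tree are disjoint, so they are incomplete independently. The
probability that some $d$-tree has more than $m/d^3$ incomplete leaves is thus at
most $(d+2)^m\,2^m\,\beta_d^{m/d^3}\le2^{-d}$. The sum over $d\ge d_0$ is less
than one.
\end{proof}

For linear depth we use a pad of fixed length that can be altered by changing few
variables.

\begin{lemma}\label{lem:pad2}
Let $\Delta\le16\ell^4$. There is a function $g\colon\bits^\ell\to[\Delta]$ such
that the following hold for all $x\in\bits^\ell$, $J\subseteq[\ell]$ and
$a\in[\Delta]$.
\begin{enumerate}
\item If $|J|\ge6\log\ell$, then $g(x')=a$ for some $x'$ that agrees with $x$
  outside $J$.
\item If $|J|\ge\sqrt\ell/2$, then some such $x'$ differs from $x$ in at most
  $13$ coordinates.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $g$ uniformly at random. In both cases there are at least $\ell^6$
candidates for $x'$, because $\ell$ is large. All of them fail with probability at
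most $\exp(-\ell^6/\Delta)\le\exp(-\ell^2/16)$. There are at most
$2\cdot4^\ell\Delta$ requirements, so a union bound completes the proof.
\end{proof}

\subsection{Lower bounds for regular resolution}

Let $g$ be as in Lemma~\ref{lem:pad}. If block $i$ has value $x_i$ and
$g(x_i)=(a,b)$, we call $e_i(a)$ the \emph{first hole} of $i$ and $e_i(b)$ its
\emph{second hole}.

\begin{definition}
The formula $F_{\ell,N}$ has the following clauses. Take pigeons $i\ne j$,
$i'\ne j'$ and $b$, which need not otherwise be distinct. Take an assignment
$\alpha$ to all variables of their blocks under which $i$ and $j$ have the same
first hole $h$, the pigeons $i'$ and $j'$ have the same second hole $h'$, and
\[
  h+h'\equiv b\pmod N.
\]
Then $F_{\ell,N}$ contains the clause on these variables that is falsified exactly
by $\alpha$.
\end{definition}

This is a $5\ell$-CNF formula. It is unsatisfiable, since any assignment has a
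collision among the first holes and a collision among the second holes.

Fix a regular refutation of $F_{\ell,N}$. We define a random walk from the empty
clause, in which we answer each query and move to the falsified premise. No
variable is queried twice, and the answers always falsify the current clause.

\paragraph{The state.}
Each block is \emph{open} or \emph{closed}. We keep two list systems, $A$ for the
first holes and $A'$ for the second.
\begin{itemize}
\item In an open block $i$, the answers so far define a complete subcube of some
  dimension $d\ge d_0$. The \emph{level} of $i$ is $\sigma=\lfloor d/20\rfloor$,
  and $A_i=A'_i=L^\sigma_i$.
\item A closed block $i$ has a fixed value that agrees with the answers so far.
  Its level is $0$. The lists $A_i$ and $A'_i$ consist of the first and the second
  hole of that value, respectively.
\end{itemize}
Call $s\in[\ell]$ \emph{crowded} if at least $4\varphi_s$ blocks have level at
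least $s$. Any crowded $s$ is at least $2$. At the start all blocks are open, and
$\lfloor\ell/20\rfloor$ is crowded. The walk \emph{stops} as soon as no $s$ is
crowded. Until then, let $s^*$ be the largest crowded value. Levels only fall, so
$s^*$ never increases. We maintain that $A$ and $A'$ are $s^*$-safe. This holds
initially by Lemma~\ref{lem:lists}.

\paragraph{A step.}
A query in a closed block is answered from its fixed value. Suppose that the query
is in an open block $i$ of dimension $d$ and level $\sigma$. We apply the first
rule that fits, with $s^*$ evaluated before the step.
\begin{enumerate}
\item If $d=d_0$, or if one of the two answers would give an incomplete subcube,
  close $i$.
\item If $d=20\sigma$, and one of $A[i\gets L^{\sigma-1}_i]$ and
  $A'[i\gets L^{\sigma-1}_i]$ is not $s^*$-safe, close $i$.
\item Otherwise answer with a fair coin. If $d=20\sigma$, replace both lists of
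  $i$ by $L^{\sigma-1}_i$.
\end{enumerate}
To close $i$, note that at least $4\varphi_{s^*}-1\ge3\varphi_{s^*}$ other blocks
have level at least $s^*$. Lemma~\ref{lem:close} gives holes
$h,h'\in L^\sigma_i$ such that $A[i\gets\{h\}]$ and $A'[i\gets\{h'\}]$ are
$s^*$-safe. The subcube of $i$ is complete, so it contains a value with first hole
$h$ and second hole $h'$. We fix this value and answer the query from it. All
these choices are made by a fixed rule, so the coins determine the walk.

Every step preserves the conditions on the state. In particular, $A$ and $A'$ are
$2$-safe at all times, including when the walk stops.

\begin{lemma}\label{lem:memory}
At every point of the walk, the current clause is not an axiom, and it contains
every variable queried so far.
\end{lemma}
\begin{proof}
Fix a block $b$. By $2$-safety and Lemma~\ref{lem:spare}, the sets $A(R(A))$ and
$A'(R(A'))$ each have more than $3N/4-1\ge N/2$ elements. Hence there are $h$ in
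the first and $h'$ in the second with $h+h'\equiv b\pmod N$. By
Lemma~\ref{lem:spare} we can choose first holes from $A$ whose only collision is
in $h$, and second holes from $A'$ whose only collision is in $h'$. The subcubes
of open blocks are complete, so these choices are realised by a total assignment
$x$ that extends the answers. Every axiom falsified by $x$ contains all variables
of block $b$.

The assignment $x$ falsifies the current clause $C$. If $C$ were an axiom, it
would therefore contain every block $b$. But an axiom involves at most five
blocks.

Now let $v$ be a queried variable, and take $b$ to be its block. Following
premises falsified by $x$ leads from $C$ to an axiom, and this axiom contains $v$.
If $v$ did not occur in $C$, it would be a pivot on this path. It is also a pivot
on the path from the empty clause to $C$, contradicting regularity.
\end{proof}

Since the walk never reaches an axiom, it must stop. We next count the coins.

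\begin{lemma}\label{lem:coins}
The expected number of coins tossed is at least $n-(d_0+941)N$.
\end{lemma}
\begin{proof}
Let $d_i$ be the dimension of block $i$ when it is closed, or when the walk stops
if it is still open then. The number of coins is $n-\sum_id_i$. We split the sum
into three parts.

\emph{Blocks that stay open.} At the end no $s$ is crowded, so the levels sum to
at most $\sum_s4\varphi_s\le4N$. An open block of level $\sigma$ has dimension
below $20(\sigma+1)$. These blocks contribute at most $100N$.

\emph{Blocks closed by Rule 1.} Those with $d_i=d_0$ contribute at most $d_0N$.
Let $d>d_0$. We may generate the coins from a uniformly random $z\in\bits^n$,
using $z(v)$ as the coin for $v$. Fix $z$ outside block $i$. While $i$ is open,
the next query in block $i$, if there is one, is determined by the earlier answers
in that block. These queries, including the one that closes $i$, form a decision
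tree. Truncate and extend it to a $(d-1)$-tree. If Rule~1 closes $i$ at dimension
$d$, then the path of $z$ in this tree passes through the parent of an incomplete
leaf. By Lemma~\ref{lem:pad} this has probability at most $2/(d-1)^3$. The
expected contribution is at most $N\sum_{d>d_0}2d/(d-1)^3\le N$.

\emph{Blocks closed by Rule 2.} Fix $s\ge1$. Let $X$ be the set of blocks $i$
closed by this rule at level $s+1$ for which $A[i\gets L^s_i]$ was not
$s^*$-safe. The system $A[i\gets\{h\}]$ chosen at that step was $s^*$-safe, so it
has a spare pigeon that $A[i\gets L^s_i]$ lacks. Lemma~\ref{lem:few} gives
$|X|\le7\varphi_s$. The same holds for $A'$. These blocks contribute at most
\[
  \sum_{s\ge1}14\varphi_s\cdot20(s+1)=840N.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:regular}
There is an absolute constant $C$ with the following property. For all
sufficiently large $k$, and all $n$ sufficiently large in terms of $k$, there is
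an unsatisfiable $k$-CNF formula on at most $n$ variables every regular refutation
of which has size at least $2^{(1-C/k)n}$.
\end{theorem}
\begin{proof}
Let $\ell=\lfloor k/5\rfloor$, and assume first that $n=\ell N$. Take any regular
refutation of $F_{\ell,N}$. A run of the walk that tosses $c$ coins has
probability $2^{-c}$. The entropy of the run thus equals the expected number of
coins. By Lemma~\ref{lem:coins} there are at least $2^{n-(d_0+941)N}$ distinct
runs.

Two distinct runs first differ in the coin for some variable $v$. By
Lemma~\ref{lem:memory} their final clauses both contain $v$, and they contain it
with opposite signs. So distinct runs end in distinct clauses. As $N=O(n/k)$, the
bound follows.

For general $n$ take $N=\lfloor n/\ell\rfloor$. This discards fewer than
$k\le n/k$ variables, which adds at most one to $C$.
\end{proof}

Together with Theorem~\ref{thm:upper}, this determines the savings.

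\begin{corollary}
$\ereg(k)=\Theta(1/k)$.
\end{corollary}

\subsection{Lower bounds for linear depth}

Let $s=\lceil\log\ell\rceil$ and $\Delta=16^s\le16\ell^4$, and let $g$ be as in
Lemma~\ref{lem:pad2}. If block $i$ has value $x_i$, its \emph{hole} is now
$e_i(g(x_i))$.

\begin{definition}
The formula $G_{\ell,N}$ has one clause for each pair of distinct blocks and each
assignment to them under which they have the same hole. The clause contains all
variables of the two blocks and is falsified exactly by that assignment.
\end{definition}

This is an unsatisfiable $2\ell$-CNF formula.

\begin{lemma}\label{lem:lazy}
Let $t$ be an integer with $6\log\ell\le t<\ell/2$. Put $w=n-3tN$, and let
$\rho=13$ if $t\ge\sqrt\ell/2$ and $\rho=t$ otherwise. Take a refutation of
$G_{\ell,N}$ of depth at most $d$. Then every $z\in\bits^n$ is within Hamming
distance
\[
  \rho\cdot\min\{\,d/t,\ N+(d-w)/t\,\}
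\]
of an assignment that falsifies a clause of the refutation of width at least $w$.
\end{lemma}
\begin{proof}
Let $a=\lceil\varphi_s\rceil\le2N/\ell$ and $W=N-3a$. As $t\ge6$, we have
$W(\ell-2t)\ge n-2tN-6N\ge w$.

We walk from the empty clause. A variable is \emph{free} if it does not occur in
the current clause. We maintain a total assignment $x$ that falsifies this clause,
and a good matching $\mu$ in the sense of Lemma~\ref{lem:good}, such that
\begin{itemize}
\item every matched block $i$ has at most $2t$ free variables, and has hole
  $\mu(i)$ under $x$;
\item every unmatched block has more than $t$ free variables.
\end{itemize}
Initially $x=z$ and $\mu$ is empty. We stop when $|\mu|=W$.

The current clause is never an axiom. Otherwise its two blocks would have no free
variables, so they would be matched and have different holes under $x$, and $x$
would satisfy the clause.

In one step we move to a premise falsified by $x$. We then remove from $\mu$ all
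blocks with more than $2t$ free variables. Only the block $i$ of the pivot can
have lost a free variable, and it has lost at most one. If $i$ is unmatched and
now has exactly $t$ free variables, we \emph{insert} it. That is, we extend $\mu$
to $i$ by Lemma~\ref{lem:good}, and we use Lemma~\ref{lem:pad2} to give $i$ the
hole $\mu(i)$ by changing at most $\rho$ of its free variables in $x$. This
restores the invariants.

The walk must therefore stop, and it does so at a clause of width at least
$W(\ell-2t)\ge w$. It remains to bound the number $c$ of insertions. The first
insertion of a block is preceded by at least $\ell-t\ge t$ pivots in that block.
Each later one is preceded by at least $t$ pivots in that block since its last
removal. If $f$ blocks are inserted at least once, then $W\le f\le N$ and
\[
  d\ge f(\ell-t)+(c-f)t.
\]
This gives $c\le d/t$. Since $f(\ell-t)\ge w$, it also gives $c\le N+(d-w)/t$.
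Finally, $x$ differs from $z$ in at most $\rho c$ variables.
\end{proof}

\begin{theorem}\label{thm:depth}
There is an absolute constant $C$ with the following property. For all
sufficiently large $k$, and all $n$ sufficiently large in terms of $k$, there is
an unsatisfiable $k$-CNF formula on at most $n$ variables for which the following
hold.
\begin{enumerate}
\item For $1/k\le\gamma\le1$, every refutation of depth at most $\gamma kn$ has
  size at least $2^{(1-C\sqrt{\gamma\log(2/\gamma)})n}$.
\item Every refutation of depth at most $n$ has size at least
  $2^{(1-C\log^2k/k)n}$.
\item Every refutation has width at least $(1-C\log k/k)n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\ell=\lfloor k/2\rfloor$. We assume that $n=\ell N$, since rounding affects
only the constants, and take $G_{\ell,N}$.

Let $r\le n$ be an upper bound on the distance in Lemma~\ref{lem:lazy}. From each
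clause of width at least $w$ select $w$ literals on distinct variables. A random
$z$ satisfies at most $r$ of them with probability at most
$2^{-w}\sum_{j\le r}\binom nj\le2^{-w}(en/r)^r$. By Lemma~\ref{lem:lazy}, every
$z$ does so for some clause. The size $S$ of the refutation thus satisfies
\begin{equation}\label{eq:size}
  \frac{\log S}{n}\ \ge\ 1-\frac{3t}{\ell}-\frac rn\log\frac{en}{r}.
\end{equation}

\emph{1.} Put $\eta=\sqrt{\gamma\log(2/\gamma)}$. We show that
$\log S\ge(1-84\eta)n$, so we may assume $\eta\le1/84$. Let
$t=\lceil\eta\ell\rceil$. Since $\eta\ge1/\sqrt k$ and $k\le3\ell$, we have
$\sqrt\ell/2\le t\le2\eta\ell<\ell/2$. Hence $\rho=13$, and we may take
\[
  \frac rn=\frac{39\gamma}{\eta}=\frac{39\eta}{\log(2/\gamma)}.
\]
This number lies between $\gamma$ and $1$, so
$\log(en/r)\le\log(e/\gamma)\le2\log(2/\gamma)$. The two terms subtracted
in~\eqref{eq:size} are then at most $6\eta$ and $78\eta$.

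\emph{2.} Let $t=\rho=\lceil6\log\ell\rceil$. For $d=n$ we have $N+(d-w)/t=4N$, so
we may take $r/n=4t/\ell$. Both terms subtracted in~\eqref{eq:size} are
$O(\log^2k/k)$.

\emph{3.} With the same $t$, Lemma~\ref{lem:lazy} gives a clause of width at least
$(1-3t/\ell)n$, whatever the depth.
\end{proof}

\paragraph{Section summary.}
Pads of variable length let the adversary answer all but $O(n/k)$ variables at
random, in expectation. The extra block in each clause forces a regular refutation
to record all these answers. Without regularity, pads that are cheap to alter give
bounds of SETH strength up to depth a small multiple of $kn$.

\section{Discussions and Conclusions}

We have shown that the savings which the switching lemma gives to regular
resolution are optimal up to a constant factor. We have also shown that resolving
each variable a bounded number of times does not allow savings independent of $k$.
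As in~\cite{LW}, the exponent is governed by the cost of one random pad shared by
all constraints.

\subsection{Regarding unrestricted resolution}

Neither argument applies as it stands to unrestricted refutations. Such a
refutation can resolve away the extra block of $F_{\ell,N}$ at the outset, so
Lemma~\ref{lem:memory} fails. Lemma~\ref{lem:lazy} remains true, but its bound on
the distance says nothing once the depth is a large multiple of $kn$.

\subsection{Future work}

\textbf{Rates.} For refutations of depth $2n$ we have placed the savings between
$\Omega(1/k)$ and $O(\sqrt{\log k/k})$. Can such refutations save more than
regular ones by an unbounded factor?

\textbf{Explicit formulas.} For fixed $k$ the pads can be found by exhaustive
search, but the lists of Lemma~\ref{lem:lists} are random. We have also made no
attempt to optimise the constant in Theorem~\ref{thm:regular}.

\textbf{Parities.} Do Theorems~\ref{thm:regular} and~\ref{thm:depth} extend to
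resolution over parities, as the depth-$n$ bound of~\cite{EI} does?

\end{document}
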